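\documentclass[12pt,leqno]{amsart}
\usepackage{times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbf R}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\cg}{\mathcal G}
\newcommand{\ch}{\mathcal H}
\newcommand{\ci}{\mathcal I}
\newcommand{\cl}{\mathcal L}
\newcommand{\cp}{\mathcal P}
\newcommand{\cs}{\mathcal S}
\newcommand{\cv}{\mathcal V}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfr}{\mathsf r}
\newcommand{\jy}{\langle y\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Global solutions of a quadratic Schr\"odinger equation]
{Global existence and scattering for a quadratic Schr\"odinger equation in $\mathbf{R^{1+1}}$: a normal form from spatial infinity}
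\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55 (35B40, 35C06, 35K58)}
\keywords{Schr\"odinger equations, normal forms, very singular solution}

\begin{abstract}
For the equation $iu_t+u_{xx}=u^2$ on the line, we prove that small, smooth, compactly supported data $\ve\phi$ produce global solutions whenever $\int\phi\neq0$ lies in the closed fourth quadrant. This includes all $\phi\geq 0$. The solutions decay like $t^{-1/2}$ and scatter in $L^2$.

The behavior is not perturbative. In the region $|x|\lesssim\sqrt t$ the solution has size $1/t$ and converges to a self-similar profile that depends on neither $\ve$ nor $\phi$. This profile is the very singular solution of the heat equation with absorption, evaluated on a complex ray.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about the long time behavior of small solutions of
\begin{equation}\label{nls}
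\left|\begin{array}{l}
iu_t+u_{xx}=u^2,\qquad (t,x)\in\R_+\times\R,\\
u(0,x)=u_0(x).
\end{array}\right.
\end{equation}
The local theory is well understood. Well-posedness was proved in $L^2$ by Tsutsumi \cite{Tsu}, in $H^{-3/4+}$ by Kenig-Ponce-Vega \cite{KPV}, and in the optimal space $H^{-1}$ by Bejenaru-Tao \cite{BT}. Oh-Stefanov \cite{OS} reached $H^{-1+}$, and allowed fractional derivatives on the nonlinearity, by a normal form in the spirit of Shatah \cite{Sh}. Their equation $u_t+iu_{xx}=u^2$ is \eqref{nls} after the substitution $u\to i\bar u$. Since \eqref{nls} has no conserved mass or energy, these results do not yield global solutions.

Global results become harder as the dimension drops. In $\R^3$, small localized solutions are global and scatter, by Hayashi-Mizumachi-Naumkin \cite{HMN} and Germain-Masmoudi-Shatah \cite{GMS3}. In $\R^2$ the quadratic power is critical. There, \cite{GMS2} proves global existence when the nonlinearity carries a derivative at low frequencies, and Liu \cite{Liu} recently proved almost global existence without one. Murphy-Pusateri \cite{MP} had done the same for cubic terms on the line.

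On the line the quadratic power is subcritical. The large time asymptotics that we know of concern nonlinearities with derivatives, see Ozawa \cite{Oz} and Hayashi-Naumkin \cite{HN1,HN2}. For the nonlinearity $|u|^2$ small solutions can blow up, as shown by Ikeda-Wakasugi \cite{IW}. For $u^2$ on the torus, Jaquette-Lessard-Takayasu \cite{JLT} found global solutions near constants. We know of no global result for \eqref{nls} with small localized data of nonzero mean.

The obstacle is the following. If $u_0=\ve\phi$ and $\int\phi\ne0$, the second Picard iterate is as large as the first at time $\ve^{-2}$. On that scale the data look like a Dirac mass of unit size. Thus the small data problem contains a large data problem.

To state the result, let $f$ be the profile of the \emph{very singular solution} $t^{-1}f(z/\sqrt t)$ of $v_t=v_{zz}-v^2$, found by Brezis-Peletier-Terman \cite{BPT}. It is the unique positive even solution of
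\begin{equation}\label{vss}
f''+\tfrac y2f'+f=f^2
\end{equation}
with $y^2f(y)\to0$ at infinity. For some $A>0$ it satisfies $f(y)\sim Aye^{-y^2/4}$ as $y\to+\infty$. We write $\hat u(\xi)=\int e^{-ix\xi}u(x)dx$.

\begin{theorem}\label{main}
Let $\phi\in C_0^\infty(\R)$ satisfy $\int\phi\neq0$ and $-\frac\pi2\le\arg\int\phi\le0$. There are $\ve_0,C>0$ such that for $0<\ve<\ve_0$, the solution of \eqref{nls} with $u_0=\ve\phi$ belongs to $C([0,\infty),H^s)$ for all $s$, and
\begin{equation}\label{decay}
\|u(t)\|_{L^\infty}\le C\ve(1+t)^{-1/2}.
\end{equation}
The profile $f$ extends from $y>0$ holomorphically to $|\arg y|<\pi/4$, and continuously to the closed sector. Locally uniformly in $y\in\R$,
\begin{equation}\label{core}
\lim_{t\to\infty}t\,u(t,\sqrt t\,y)=-if(e^{-i\pi/4}|y|).
\end{equation}
Finally, there is $u_+\in L^2$ such that
\begin{equation}\label{scat}
\lim_{t\to\infty}\|u(t)-e^{it\p_x^2}u_+\|_{L^2}=0,\qquad
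\lim_{\xi\to0}\frac{\widehat{u_+}(\xi)}{|\xi|}=-4i\sqrt\pi A .
\end{equation}
\end{theorem}

\noindent{\bf Remarks:}
\begin{itemize}
\item The limits in \eqref{core} and \eqref{scat} do not depend on $\ve$ or $\phi$.
\item The free solution has size $\ve t^{-1/2}$ for $|x|\le\sqrt t$, and $\widehat{u_0}(0)\ne0$. The nonlinear solution has size $1/t$ there, and $\widehat{u_+}(0)=0$. So the nonlinearity removes the whole zero mode, however small $\ve$ is.
\item The proof covers the open set of phases $\cos(\arg\int\phi+\frac\pi4)>0.7$. We make no claim for the other phases, or for data without compact support.
\end{itemize}

Since $\bar u(-t)$ solves \eqref{nls} whenever $u$ does, we obtain the following.
\begin{corollary}
If $\phi\in C_0^\infty(\R)$ is real and $\int\phi>0$, then for small $\ve>0$ the solution with data $\ve\phi$ exists for all $t\in\R$ and scatters in both time directions.
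\end{corollary}

The proof rotates $x$ by $45^\circ$, which turns \eqref{nls} into the heat equation with absorption. The heat flow is controlled on the real axis by the maximum principle. The problem is to continue it back to the Schr\"odinger ray without meeting a pole. We do this by solving the equation sideways, from $z=+\infty$, in terms of the linear wave that the solution radiates. A normal form reduces this to a cubic problem, whose power series converges for waves below an explicit size $M_*=1.479\ldots$. A positivity property of the heat flow shows that the actual wave has size at most $1.47$.

Several ingredients have antecedents. The quadratic term of our normal form is a product of antiderivatives, as in \cite{OS}. Complex time for the quadratic heat equation goes back to Masuda \cite{Mas}, and was linked to \eqref{nls} in \cite{COS}. Singularities in complex space are studied in \cite{FKW}. Lemma \ref{pick} is related to the invariance of half-planes used in \cite{GNSY}. Convergence to the very singular solution for the heat flow is known in various forms, see \cite{KP,BK,MMP}.

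Section \ref{prelim} collects facts on Gaussians, the heat equation and the Picard iterates. The normal form is set up in Section \ref{setup} and estimated in Section \ref{nfest}. Sections \ref{heatflow} and \ref{bdry} bound the radiated wave, and Section \ref{concl} completes the proof. Section \ref{last} comments on the hypotheses.

\section{Some notations and preliminaries}\label{prelim}
\subsection{Gaussians and the Laplace transform}
Put $\om=e^{-i\pi/4}$ and $D=\p_z^2-\p_t$, and let $\Sigma$ be the closed sector $|\arg z|\le\pi/4$. We write $y=z/\sqrt t$, $\jy=1+|y|$, and
\begin{gather*}
g_\si(z)=(4\pi\si)^{-1/2}e^{-z^2/4\si},\qquad P_\si=-2\p_zg_\si=\tfrac z\si g_\si,\\
\cp h(t,z)=\int_0^th(b)P_{t-b}(z)\,db,\qquad \Gamma(t,z)=t^{-1}e^{-3z^2/16t}.
\end{gather*}
Thus $\cp h$ solves the linear heat equation on $z>0$ with boundary value $h$. The kernel of $e^{it\p_x^2}$ is $K_t(x)=\om g_t(\om x)$. If $v$ is holomorphic in $z$ and solves
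\begin{equation}\label{heat}
v_t=v_{zz}-v^2,\qquad\text{that is,}\quad Dv=v^2,
\end{equation}
then $u(t,x)=-iv(t,\om x)$ solves the equation in \eqref{nls}. We will use the identity
\begin{equation}\label{prod}
g_\si(z-\zeta)g_{\si'}(z-\zeta')=g_{\si+\si'}(\zeta-\zeta')\,
g_{\frac{\si\si'}{\si+\si'}}\Big(z-\frac{\si'\zeta+\si\zeta'}{\si+\si'}\Big).
\end{equation}
Also, since $\Re z\ge|z|/\sqrt2$ on $\Sigma$,
\begin{equation}\label{horiz}
\int_0^\infty e^{-\Re(z+\rho)^2/\si}d\rho\le
\frac{C\sqrt\si}{1+|z|/\sqrt\si}\,e^{-\Re z^2/\si},\qquad z\in\Sigma.
\end{equation}
Integrals $\int_z^\infty$ are always taken along horizontal rays.

For $k>0$ let $\cl F=\int_0^\infty e^{-k^2t}F(t)dt$. Then $\cl g=e^{-kz}/2k$ and $\cl P=e^{-kz}$ for $z\in\Sigma\setminus\{0\}$. Call $F$ \emph{narrow} if $|F|\le C(t+t^{-1})^Ne^{-z^2/2t}$ for $t,z>0$ and some $N$. In that case $\cl F=O(e^{-1.2kz})$ as $z\to+\infty$. If $w''-k^2w=G=O(e^{-1.2kz})$ and $w$ is bounded at $+\infty$, then
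\begin{equation}\label{ode}
w(z)=\alpha e^{-kz}+\int_z^\infty\frac{\sinh k(z'-z)}{k}G(z')dz',\qquad
\alpha=\lim_{z\to\infty}e^{kz}w(z).
\end{equation}
In particular, \emph{a narrow solution of $Dq=0$ on $t,z>0$ vanishes}.

\subsection{The heat equation with absorption}
By Brezis-Friedman \cite{BF}, for each $c>0$ equation \eqref{heat} has a unique nonnegative solution $U(t,z;c)$ on $\R$ with data $c\delta$. It is the limit of the solutions with data $cg_\si$ as $\si\to0$, and $0<U\le\min(cg_t,1/t)$. By scaling, $U=t^{-1}V(y,c\sqrt t)$. By Kamin-Peletier \cite{KP}, $V(y,\ga)$ increases to $f(y)$ as $\ga\to\infty$. In particular $f\le1$.

\begin{lemma}\label{Abound}
We have $f(y)=Aye^{-y^2/4}+O(e^{-y^2/2})$ for $y\ge0$, and $A<0.51$.
\end{lemma}
\begin{proof}
If $f=ye^{-y^2/4}w$, then \eqref{vss} reads $(y^2e^{-y^2/4}w')'=yf^2$. Since $w\to A$,
$$
f(y)=ye^{-y^2/4}\Big(A+\int_y^\infty s^{-2}e^{s^2/4}\int_s^\infty \rho f(\rho)^2d\rho\,ds\Big).
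$$
This gives the first claim, as well as $f(0)=\int_0^\infty yf^2dy$ and $f\ge Aye^{-y^2/4}$. Inserting the last bound in the formula gives $f\ge Aye^{-y^2/4}+2A^2e^{-y^2/2}$. Therefore
$$
1\ge f(0)=\int_0^\infty yf^2dy\ge2A^2+\sqrt\pi\,(4/3)^{3/2}A^3+2A^4 .
$$
At $A=0.51$ the right side exceeds $0.52+0.36+0.13>1$.
\end{proof}

A \emph{complete Bernstein function} on $(0,\infty)$ is one of the form
$$
a_0+a_1c+\int_{(0,\infty)}\frac{c}{\tau+c}\,\nu(d\tau),\qquad a_0,a_1,\nu\ge0.
$$
These functions form a convex cone that is closed under composition and under pointwise limits \cite[Chapters 6, 7]{SSV}. If such a function is bounded and vanishes at $0+$, then $a_0=a_1=0$, and the mass of $\nu$ is its supremum.

\begin{lemma}\label{pick}
The function $c\mapsto U(t,z;c)$ is a complete Bernstein function. It extends holomorphically to $\Re c>0$ as a solution of \eqref{heat}, and
\begin{gather*}
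|U(c)|\le\sqrt2\,U(|c|),\qquad \Re U(c)\ge U(\Re c),\\
|f(y)-V(y,\ga)|\le\sqrt2\,\big(f(y)-V(y,|\ga|)\big).
\end{gather*}
\end{lemma}
\begin{proof}
By the Lie-Trotter formula, the solution with data $cg_\si$ is a limit of compositions of the linear heat flow and the maps $w\mapsto w/(1+sw)$, $s>0$. Both preserve the complete Bernstein property in $c$. Letting $\si\to0$, we get $V(y,\ga)=\int\frac{\ga}{\tau+\ga}\nu_y(d\tau)$, where $\nu_y$ has mass $f(y)$. The inequalities follow from $|\tau+\ga|\ge(\tau+|\ga|)/\sqrt2$ and $\Re\frac1{\tau+\ga}\le\frac1{\tau+\Re\ga}$. Duhamel's formula persists by analytic continuation.
\end{proof}

\begin{lemma}\label{barrier}
Given $\ga_1>0$, there are $\kappa\in(0,\frac14)$ and $C$ with the following property. Let $c>0$ and $c\sqrt{t_0}\ge\ga_1$. Let $d\ge0$ be bounded and satisfy
$$
d_t\le d_{zz}-(2U(c)-\kappa/t)d\quad(t>t_0),\qquad d(t_0)\le\eta\Gamma(t_0).
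$$
Then $d\le C\eta(t/t_0)^{-\kappa}\Gamma$. Moreover, for $\Re\ga>0$,
\begin{equation}\label{rate}
|f(y)-V(y,\ga)|\le C|\ga|^{-2\kappa}e^{-3y^2/16}.
\end{equation}
\end{lemma}
\begin{proof}
Let $G=e^{-3y^2/16}$ and $V=tU$, so that $V(y,\ga_1)\le V\le f\le CG$ for $t\ge t_0$. The function $\Psi=t^{-\kappa}(U+\delta\Gamma)$ is comparable to $t^{-\kappa}\Gamma$, and
$$
t^{2+\kappa}\big(\Psi_t-\Psi_{zz}+(2U-\tfrac\kappa t)\Psi\big)\ge
V^2+\delta\big(\tfrac3{64}y^2-\tfrac58\big)G-2\kappa(V+\delta G).
$$
Choose $\delta>0$ with $V(y,\ga_1)^2\ge2\delta$ for $|y|\le5$. Then the first two terms add up to at least $\delta G/2$ for all $y$. So $\Psi$ is a supersolution for small $\kappa$, and the first claim follows by comparison. It applies to $d=t^{-1}f(y)-U$. Together with Lemma \ref{pick}, this gives \eqref{rate}.
\end{proof}

\subsection{The Picard iterates}
From now on we normalize $\int\phi=1$ and write the data as $u_0=\om c\phi$, with $c$ complex. The data of Theorem \ref{main} correspond to $|\arg c|\le\pi/4$. Constants may depend on $\phi$, but not on $c$. Let $u^{(n)}$ be the Taylor coefficients of the solution at $c=0$.

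\begin{lemma}\label{picard}
Let $\operatorname{supp}\phi\subset[-R,R]$. There are functions $v^{(n)}(t,z)$, entire in $z$, such that $v^{(n)}(t,\om x)=iu^{(n)}(t,x)$ and $Dv^{(n)}=\sum_{j=1}^{n-1}v^{(j)}v^{(n-j)}$. They satisfy $|u^{(n)}|\le C^nt^{n/2-1}$ and
\begin{equation}\label{timeone}
|v^{(n)}(1,z)|\le C^ne^{-|z|^2/8}\quad\text{for }|\arg(\pm z)|\le\pi/8 .
\end{equation}
If $\operatorname{supp}\phi\subset[-R,0]$, there are also $h^{(n)}\in C^1(0,\infty)$ such that, for $z\ge0$,
\begin{equation}\label{split}
|h^{(n)}|+|t\p_th^{(n)}|+e^{z^2/4t}|v^{(n)}|+e^{z^2/2t}|v^{(n)}-\cp h^{(n)}|\le C^nt^{n/2-1}.
\end{equation}
Moreover $v^{(1)}=\cp h^{(1)}$, and $h^{(1)}$ and $\p_th^{(1)}$ are bounded.
\end{lemma}
\begin{proof}
We construct measures $\beta^{(n)}_t$ such that
$$
v^{(n)}(t,z)=\int g_{t-b}(z-\om x')\,\beta^{(n)}_t(db,dx').
$$
Put $\beta^{(1)}_t=\delta_0(db)\phi(x')dx'$. For $n\ge2$, formula \eqref{prod} represents $\sum_jv^{(j)}v^{(n-j)}$ at time $s$ by a measure $N^{(n)}_s$. We put $\beta_t^{(n)}=-\int_0^tN_s^{(n)}ds$. This is Duhamel's formula, both for \eqref{heat} and, on the line $z=\om x$, for \eqref{nls}.

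By induction, $x'$ stays in the convex hull of $\operatorname{supp}\phi$, the measure $\beta^{(n)}_t$ lives on $t/n\le t-b\le t$, and $N^{(n)}_s$ lives on $s/n\le s-b\le s/2$. The factor $g_{\si+\si'}(\om(x'-x''))$ coming from \eqref{prod} has modulus $g_{\si+\si'}(0)$, and $\si+\si'\ge4s/n$. Hence $\|\beta_t^{(n)}\|\le B_nt^{(n-1)/2}$, where $B_1=\|\phi\|_{L^1}$ and $B_n=\sum_jB_jB_{n-j}\le C^n$. This bounds $u^{(n)}$. It also gives \eqref{timeone}, because $\Re(z-\om x')^2\ge|z|^2/2-C$ in that region and $1\le(1-b)^{-1}\le n$.

Now run the same recursion with $\phi$ replaced by $\|\phi\|_{L^1}\delta_0$ and with all signs positive. This gives positive measures $\bar N_s^{(n)}$ in $b$ that dominate the $b$-marginals of $|N_s^{(n)}|$ and obey the same mass bounds. By scaling, $\int_0^\infty\bar N^{(n)}_sds=\bar B_nb^{(n-3)/2}db$. Only $s\le2$ contributes to $b\le1$, so $\bar B_n\le C^n$. Consequently
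\begin{equation}\label{tv}
\int_{b<t}(t-b)^{-1/2}\int_0^\infty|N_s^{(n)}|\,ds\le C^nt^{n/2-1}.
\end{equation}

Let $\operatorname{supp}\phi\subset[-R,0]$ and $z\ge0$. Then $z-\om x'\in\Sigma$ and $\Re(z-\om x')^2\ge z^2$. Put $\beta_\infty^{(1)}=\beta_t^{(1)}$ and $\beta^{(n)}_\infty=-\int_0^\infty N_s^{(n)}ds$, and define
$$
\ell^{(n)}(t,z)=\int_{b<t}g_{t-b}(z-\om x')\,\beta_\infty^{(n)}(db,dx'),\qquad h^{(n)}(t)=\ell^{(n)}(t,0).
$$
We have $\cl\ell^{(n)}=e^{-kz}\cl h^{(n)}$, so $\ell^{(n)}=\cp h^{(n)}$. The difference $v^{(n)}-\ell^{(n)}$ is represented by the restriction of $\int_t^\infty N_s^{(n)}ds$ to $b<t$, which lives on $b\ge t/2$. With \eqref{tv}, this proves \eqref{split} except for the derivative.

The function $h^{(n)}(t)$ is an $n$-linear form in $\phi\in L^1$ of norm at most $C^nt^{n/2-1}$. Replacing $\phi$ by $\la^2\phi(\la\cdot)$ turns it into $\la^2h^{(n)}(\la^2t)$. Differentiating at $\la=1$ bounds $t\p_th^{(n)}$. Finally, $h^{(1)}(t)=\om^{-1}(e^{it\p_x^2}\phi)(0)$.
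\end{proof}

\section{Proof of Theorem \ref{main}}
\subsection{Setting up the normal form}\label{setup}
Given $h$, we look for a solution of \eqref{heat} in $\Sigma$ that behaves like $\cp h$ as $z\to+\infty$. The substitution
\begin{equation}\label{miura}
v=-p_z+\tfrac12p^2
\end{equation}
gives $Dv-v^2=(p-\p_z)Dp+p^2p_z-\frac14p^4$. So $v$ solves \eqref{heat} provided that
\begin{equation}\label{system}
Dp=\tfrac13p^3-r,\qquad (p-\p_z)r=\tfrac1{12}p^4 .
\end{equation}
This system has neither quadratic terms nor derivatives in the nonlinearity.

We solve it among \emph{Gaussian sums}
$$
F(t,z)=\int_{[0,t)}g_{t-b}(z)F_t(db),
$$
where $F_t$ is a measurable family of complex measures. The sum is \emph{positive} if $F_t\ge0$, and it has \emph{order} $n$ if $F_t$ lives on $t-b\le t/n$. Let $F^*$ be the sum with measures $|F_t|$. For a sum of order $n$,
\begin{equation}\label{sector}
|F(t,z)|\le F^*(t,0)\,e^{-n\Re z^2/4t},\qquad z\in\Sigma.
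\end{equation}
This is how estimates pass from the real axis to the Schr\"odinger ray. Put
$$
F_t^\sharp(b')=\int_{[0,b')}\frac{F_t(db)}{\sqrt{4\pi(b'-b)}},\qquad 0<b'<t.
$$
Since $g_\si=\int_0^\si(4\pi b)^{-1/2}P_{\si-b}\,db$, we have $F=\int_0^tF_t^\sharp(b')P_{t-b'}db'$ for $z>0$. We need three operations.
\begin{itemize}
\item By \eqref{prod}, a product of Gaussian sums is a Gaussian sum, and the orders add.
\item $\ci F=\int_z^\infty F$ is the Gaussian sum with measures $2F_t^\sharp(b')db'$.
\item $\cg F$ is the Gaussian sum with measures $\mathbf 1_{b<t}\int_t^\infty F_s(db)\,ds$. It solves $D\cg F=F$ for $z>0$, because $D(\mathbf 1_{b<t<s}\,g_{t-b})=\delta(t-s)g_{s-b}$ there.
\end{itemize}
All three preserve positivity, and $\ci,\cg$ preserve the order. The integral form of \eqref{system} is
\begin{equation}\label{integral}
p=p_1+\cg(\tfrac13p^3-r),\qquad r=\ci(\tfrac1{12}p^4-pr),
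\end{equation}
where
$$
p_1=\ci\cp h=2\int_0^th(b)g_{t-b}\,db .
$$
These equations determine recursively the terms $p_n,r_n$ of degree $n$ in $h$. They are Gaussian sums of order $n$, and $p_2=0$. None of the operations decreases $b$, so $p_n(t)$ and $r_n(t)$ depend only on $h|_{(0,t)}$. We measure $h$ in the scale invariant norm
$$
[h]=\sup_{t>0}\sqrt{\frac t\pi}\int_0^t\frac{|h(b)|}{\sqrt{t-b}}\,db .
$$

\subsection{Estimates on the normal form}\label{nfest}
Let $E=e^{-y^2/4}$. Let $\bar p_n=t^{-1/2}\sfp_n(y)$ and $\bar r_n=t^{-3/2}\sfr_n(y)$ be the terms generated by \eqref{integral} when both minus signs are changed to plus and $p_1$ is replaced by $t^{-1/2}E$. We first show that this self-similar series converges, and then that it dominates the general one. Put
$$
M_*=\frac2{\sqrt\pi}\int_0^1\frac{ds}{\sqrt{1-s^4}}=\frac{2.6220\ldots}{\sqrt\pi}=1.479\ldots
$$

\begin{lemma}\label{super}
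If $0<M<M_*$, then $\sum_nM^n(\sfp_n(0)+\sfr_n(0))<\infty$.
\end{lemma}
\begin{proof}
For $a\ge3$ we have $\cg(t^{-3/2}E^a)=t^{-1/2}E\int_y^\infty E^{-1}\int_{y'}^\infty E^a$, since both sides are narrow solutions of $Dq=t^{-3/2}E^a$. By Tonelli's theorem, $\sum M^n\sfp_n$ and $\sum M^n\sfr_n$ are the series generated by
\begin{equation}\label{profile}
\sfp=ME+E\int_y^\infty E^{-1}\int_{y'}^\infty(\tfrac13\sfp^3+\sfr),\qquad
\sfr=\int_y^\infty(\tfrac1{12}\sfp^4+\sfp\sfr).
\end{equation}
By induction on the partial sums, it suffices to find a finite nonnegative supersolution of \eqref{profile} on $[0,\infty)$. Define $\Pi(y)>M$ by
$$
\int_M^{\Pi(y)}\frac{ds}{\sqrt{s^4-M^4}}=\frac12\int_y^\infty E .
$$
This is possible for all $y\ge0$. Indeed, the integral over $(M,\infty)$ equals $\sqrt\pi M_*/2M$, and the right side is at most $\sqrt\pi/2$. Put
$$
\sfp=E\Pi,\qquad Z=E^2\sqrt{\Pi^4-M^4}\le\sfp^2,\qquad \sfr=\tfrac16\sfp Z .
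$$
Then $-\sfp'=\frac y2\sfp+\frac12Z$ and $-Z'=yZ+\sfp^3$. It follows that
\begin{gather*}
(E\Pi')'=-\tfrac12Z'\ge\tfrac12\sfp^3\ge\tfrac13\sfp^3+\sfr,\\
-\sfr'\ge\tfrac1{12}Z^2+\tfrac16\sfp^4\ge\tfrac1{12}\sfp^4+\tfrac16\sfp^2Z=\tfrac1{12}\sfp^4+\sfp\sfr .
\end{gather*}
At infinity $\Pi\to M$, $E\Pi'\to0$ and $\sfr\to0$. Integrating from there gives \eqref{profile} with $\ge$ in place of $=$.
\end{proof}

\begin{lemma}\label{compare}
We have $p_n^*(t,0)\le[h]^n\,\bar p_n(t,0)$ and $r_n^*(t,0)\le[h]^n\,\bar r_n(t,0)$.
\end{lemma}
\begin{proof}
For positive sums, write $F\preceq G$ if $F_t^\sharp\le G_t^\sharp$ on $(0,t)$ for every $t$. This implies $F\le G$ for $z>0$, and hence at $z=0$ by monotone convergence.

The relation $\preceq$ is preserved by $\ci$, by the formula for its measures. It is preserved by $\cg$, because $(\cg F)^\sharp_t=\int_t^\infty F_s^\sharp ds$ on $(0,t)$. To treat products, write $F=\int e^{-az^2/4}\mu(da)$ with $a=1/(t-b)$. Then
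$$
F_t^\sharp(t-1/a)=\sqrt a\int_{a'<a}(a-a')^{-1/2}\mu(da').
$$
Multiplying by a positive sum convolves $\mu$ with a positive measure, so it preserves $\preceq$ as well.

The definition of $[h]$ says that $p_1^*\preceq[h]\,t^{-1/2}E$. By induction, $p_n^*\preceq[h]^n\bar p_n$ and $r_n^*\preceq[h]^n\bar r_n$.
\end{proof}

Thus, for $[h]<M_*$, the series $p=\sum p_n$ and $r=\sum r_n$ converge and solve \eqref{system}. We write $\tilde p=p-p_1$, and
\begin{equation}\label{Vh}
\cv[h]=-p_z+\tfrac12p^2=\cp h-\tilde p_z+\tfrac12p^2 .
\end{equation}
It remains to estimate the derivative in \eqref{Vh} up to the boundary of $\Sigma$.

\begin{proposition}\label{sideways}
Let $h\in C^1(0,\infty)$ satisfy $[h]\le1.47$ and
\begin{equation}\label{adm}
|h(b)|+|bh'(b)|\le Lb^{-1}\min\big((b/T)^\kappa,(b/T)^{-\kappa}\big)
\end{equation}
for some $L,T,\kappa>0$. Then $\cv[h](t,\cdot)$ is continuous on $\Sigma$ and holomorphic in its interior, where it solves \eqref{heat}. With $C=C(L,\kappa)$, we have on $\Sigma$
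\begin{equation}\label{pest}
|p|\le Ct^{-1/2}|E|,\qquad
|\p_z^j\tilde p|\le Ct^{-(j+1)/2}\jy^{j-2}|E|^3\quad(j=0,1,2).
\end{equation}
For $0<B\le t/2$,
\begin{equation}\label{linear}
\Big|\cp h-\int_0^Bh(b)P_{t-b}\,db\Big|\le \frac{C|E|}{\jy}\Big(|h(B)|+\int_B^t|h'|\Big).
\end{equation}
If $h$ depends holomorphically on a parameter, with these bounds locally uniform, then so does $\cv[h](t,z)$.
\end{proposition}
\begin{proof}
Lemmas \ref{super} and \ref{compare} and \eqref{sector} give the bound on $p$, and also
$$
t^{1/2}|\tilde p|+t^{3/2}|\tfrac13p^3-r|\le C|E|^3 .
$$
They also show that $h\mapsto\tilde p$ is holomorphic on the ball $[h]<M_*$, with values in the space normed by $\sup t^{1/2}|E|^{-3}|\tilde p|$.

Replacing $h$ by $\la^2h(\la^2\cdot)$ turns $\tilde p$ into $\la\tilde p(\la^2t,\la z)$. By \eqref{adm}, the curve $\la\mapsto\la^2h(\la^2\cdot)$ is $C^1$ in the norm $[\,\cdot\,]$. Therefore $S\tilde p=(2t\p_t+z\p_z+1)\tilde p$ is $O(t^{-1/2}|E|^3)$. In the interior of $\Sigma$, the equation $D\tilde p=\frac13p^3-r$ becomes
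$$
E\,\p_z(E^{-1}\tilde p_z)=\tilde p_{zz}+\frac z{2t}\tilde p_z=\frac{S\tilde p-\tilde p}{2t}+\tfrac13p^3-r=O(t^{-3/2}|E|^3).
$$
By Cauchy's estimate, $E^{-1}\tilde p_z\to0$ along horizontal rays. Integrating from infinity and using \eqref{horiz} gives \eqref{pest} for $j=1$. A second integration gives $j=0$, and the equation gives $j=2$. In particular $\tilde p_z$ extends continuously to $\Sigma$.

Next, $P_\si=\p_\si\mathcal E_\si$, where $\mathcal E_\si=2\ci g_\si$. By \eqref{horiz}, $|\mathcal E_\si|\le C|E|/\jy$ for $\si\le t$. Integration by parts gives
$$
\int_B^thP_{t-b}\,db=h(B)\mathcal E_{t-B}+\int_B^th'\mathcal E_{t-b}\,db .
$$
This proves \eqref{linear} and the continuity of $\cp h$. Holomorphic dependence on a parameter is clear for interior $z$, and passes to the boundary by bounded convergence.
\end{proof}

\subsection{Estimates for the heat flow}\label{heatflow}
Fix a small $c_0>0$, to be decreased as needed, and let
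$$
\cs=\{c:\ 0<|c|<c_0,\ \Re c>0.7|c|\}.
$$
This open sector contains all small $c\neq0$ with $|\arg c|\le\pi/4$. Here we assume only $\operatorname{supp}\phi\subset[-R,R]$.

By \eqref{timeone}, the function $\psi(z)=\sum c^nv^{(n)}(1,z)$ is holomorphic and $O(|c|e^{-|z|^2/8})$ for $|\arg(\pm z)|\le\pi/8$ and $|c|<c_0$. For $|\arg\la|<\pi/8$, let $W_\la(s,z)$ be the bounded solution of \eqref{heat} on the real line with
$$
W_\la(0,z)=\la^2\psi(\la z).
$$
It is holomorphic in $(\la,c)$ as long as it exists. By Duhamel's formula, the Taylor coefficients of $W_1(s,z)$ at $c=0$ are the $v^{(n)}(s+1,z)$. For $|\la|=1$ the data have integral $\la c+O(|c|^2)$.

\begin{lemma}\label{stab}
There are $\ga_0,\kappa,C>0$ such that the following holds for $|\la|=1$.
\begin{enumerate}
\item[(i)] If $|c|^2(1+s)\le\ga_0^2$, then $W_\la$ exists up to time $s$ and $|W_\la|\le C|c|g_{s+2}$.
\item[(ii)] If $c\in\cs$, then $W_\la$ is global, and for $s\ge36$
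$$
|W_\la(s,z)-U(s,z;\la c)|\le C|c|^{1/2}\Lambda(s)\Gamma(s,z),
$$
where $\Lambda(s)=\min\big((|c|^2s)^{1/4},(|c|^2s)^{-\kappa}\big)$.
\end{enumerate}
The constants are uniform over the translates of $\phi$ supported in $[-R,R]$.
\end{lemma}
\begin{proof}
The data are $O(|c|g_2)$. So $X(s)=\sup_z|W_\la|/g_{s+2}$ satisfies $X(s)\le C|c|+\int_0^sX(s')^2(s'+2)^{-1/2}ds'$, which gives (i).

For (ii), note that $\Re(\la c)\ge|c|/3$. Put $d=W_\la-U(\la c)$, so that $d_s=d_{zz}-(W_\la+U)d$, and put $s_0=\ga_0^2/2|c|^2$. At time $1$ we have $|d|\le C|c|g_3$ and $\int d=O(|c|^2)$. Hence $d(1)=O(|c|^2)g_3+\p_zd_1$, with $|d_1|\le C|c|g_3$. With $G_s=g_{5s/4+3}$, it follows that
$$
|e^{(s-1)\p_z^2}d(1)|\le C(|c|s^{-1/2}+|c|^2)G_s\le C|c|s^{-1/4}G_s,\qquad 1\le s\le s_0.
$$
On this interval $|W_\la+U|\le C|c|s^{-1/2}$, and $e^{(s-s')\p_z^2}G_{s'}\le2G_s$. By Duhamel's formula, $Y=\sup_{1\le s\le s_0}\sup_zs^{1/4}|d|/G_s$ satisfies $Y\le C|c|+C\ga_0Y$. For small $\ga_0$ we get $Y\le C|c|$. Since $G_s\le C\sqrt s\,\Gamma$ for $s\ge36$, this proves (ii) up to time $s_0$.

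For $s\ge s_0$, Kato's inequality and Lemma \ref{pick} give
$$
|d|_s\le|d|_{zz}-\big(2U(\Re(\la c))-|d|\big)|d| .
$$
Take $\kappa$ from Lemma \ref{barrier} with $\ga_1=\ga_0/5$. As long as $|d|\le\kappa/s$, that lemma yields $|d|\le C|c|^{1/2}(s/s_0)^{-\kappa}\Gamma$. For small $c_0$ this improves the assumption, so it holds for all time.
\end{proof}

\subsection{The radiated wave}\label{bdry}
Now let $\operatorname{supp}\phi\subset[-R,0]$. By \eqref{split}, $h(t)=\sum c^nh^{(n)}(t)$ converges when $|c|^2t$ is small. We must continue it to $c\in\cs$ for every $t$, and bound $[h]$. We do so by expressing $h$ through the heat flow.

Consider a family $w_\la(s,z)$, holomorphic in $|\arg\la|<\pi/8$, such that $w_{\rho\la}(s,z)=\rho^2w_\la(\rho^2s,\rho z)$ for $\rho>0$. Our three examples are $W_\la$, $U(s,z;\la c)$, and the constant family $s^{-1}f(z/\sqrt s)$. The formulas
$$
m_j(\la^2s)=\la^{2j-2}\int_0^\infty z^{2j+1}w_\la(s,z)^2dz,\qquad w(\la^2s)=\la^{-2}w_\la(s,0)
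$$
define holomorphic functions $m_j$ and $w$ on $|\arg s|<\pi/4$. Put
$$
\ch[w](s)=w(s)-\sum_{j\ge0}\frac{m_j^{(j)}(s)}{(2j+1)!}.
$$

To see that this converges, suppose $|w_\la|\le L\Gamma$ for $|\la|=1$ and for times in $[s/2,4s]$. Then $|m_j(s')|\le CL^2j!(8/3)^j|s'|^{j-1}$ for $s/2\le|s'|\le4s$. If $|\si-s|\le s/100$, the circle $\{s':|s'|=1.45|s'-\si|\}$ surrounds $\si$ and lies in the region $s/2\le|s'|\le4s$, $|\arg s'|<\pi/4$. Cauchy's formula on this circle and the inequality $(2j+1)!\ge4^jj!^2$ give
\begin{equation}\label{cauchy}
\frac{|m_j^{(l)}(\si)|}{(2j+1)!}\le\frac{CL^2}s\,(0.97)^j\frac{(4s)^{j-l}}{(j-l)!},\qquad 0\le l\le j .
\end{equation}
Here we used $\frac23\cdot1.45<0.97$. So the series converges for $|\si-s|\le s/100$. The same argument applies to differences. If $|w_\la|,|\tilde w_\la|\le L\Gamma$ and $|w_\la-\tilde w_\la|\le\eta\Gamma$ for these $\la$ and times, then
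\begin{equation}\label{lip}
|\ch[w]-\ch[\tilde w]|(s)+s|\p_s(\ch[w]-\ch[\tilde w])|(s)\le C(1+L)\eta/s .
\end{equation}

For the very singular solution, $m_j$ is a multiple of $s^{j-1}$ and $m_0=f(0)/s$, so $\ch=0$. Let $h_c$ be the value of $\ch$ on the family $U(s,z;\la c)$, where $|\arg c|<3\pi/8$. Comparing this family with zero and with the very singular solution, we get from \eqref{lip}, Lemma \ref{pick} and \eqref{rate}
\begin{equation}\label{hc}
|h_c(s)|+|sh_c'(s)|\le Cs^{-1}\min\big(|c|\sqrt s,(|c|^2s)^{-\kappa}\big).
\end{equation}

The next lemma is the large data estimate on which the proof rests.
\begin{lemma}\label{size}
We have $[h_c]\le2A|c|/\Re c$. In particular, $[h_c]<1.46$ for $c\in\cs$.
\end{lemma}
\begin{proof}
Let first $c>0$. Since $U\le Cc\sqrt s\,\Gamma$, estimate \eqref{cauchy} shows that $m_j^{(l)}(0+)=0$ for $l<j$, and that we may take the Laplace transform term by term. This gives
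$$
\cl h_c=\cl U|_{z=0}-\int_0^\infty\frac{\sinh kz}{k}\cl(U^2)\,dz .
$$
Now $(\p_z^2-k^2)\cl U=\cl(U^2)$ for $z>0$, and $U^2$ is narrow. By \eqref{ode},
$$
\cl h_c(k)=\lim_{z\to\infty}e^{kz}\cl U(k,z;c).
$$
By scaling, this limit depends only on $c/k$. By Lemma \ref{pick}, it is a complete Bernstein function of $c$. It is at most $c/2k$, since $U\le cg_t$. It is also at most $2\sqrt\pi A$, since by Lemma \ref{Abound} the function $t^{-1}f(y)\ge U$ differs from $2\sqrt\pi AP_t$ by a narrow function. Hence, for a positive measure $\nu$ of mass at most $2\sqrt\pi A$,
$$
\cl h_c(k)=\int\frac{c}{k\tau+c}\,\nu(d\tau)=\int\!\!\int_0^\infty\frac c\tau e^{-c\rho/\tau}e^{-k\rho}\,d\rho\,\nu(d\tau).
$$
Inverting the transform,
$$
h_c(b)=\int\!\!\int_0^\infty\frac c\tau e^{-c\rho/\tau}P_b(\rho)\,d\rho\,\nu(d\tau).
$$
Both sides are holomorphic in $c$, so this holds for complex $c$ too. The function $b\mapsto P_b(\rho)$ has norm $\sup_t2\sqrt t\,g_t(\rho)=\pi^{-1/2}$. The first claim follows. The second holds because $2A/0.7<1.02/0.7<1.46$.
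\end{proof}

\begin{lemma}\label{match}
If $t\ge100$ and $|c|^2t$ is small, then $h(t)=\ch[W](t-1)$.
\end{lemma}
\begin{proof}
By Lemma \ref{stab}(i), $|W_\la|\le C\Gamma$ when $s\ge6$ and $|c|^2(1+s)\le\ga_0^2$. So both sides are holomorphic near $c=0$, and we compare their $n$th coefficients. Put
$$
q=v^{(n)}-\cp h^{(n)},\qquad F=Dq=\sum_jv^{(j)}v^{(n-j)},\qquad a_j(t)=\int_0^\infty z^{2j+1}F\,dz .
$$
Both $q$ and $F$ are narrow, by \eqref{split}. The function $a_j(t)$ is the $n$th coefficient of $m_j(t-1)$. By Cauchy's inequality in $c$, it satisfies \eqref{cauchy} for $t\ge20$, with an extra factor $C_nt^{n/2}$. We must show that the polynomially bounded function
$$
\Delta(t)=q(t,0)-\sum_j\frac{a_j^{(j)}(t)}{(2j+1)!}
$$
vanishes for $t\ge100$.

Let $\cl_1G=\int_{20}^\infty e^{-\zeta(t-20)}G\,dt$, with $\zeta=k^2$. Then $(\p_z^2-k^2)\cl_1q=\cl_1F-q(20,\cdot)$. We apply \eqref{ode}, where now $\alpha=0$, and expand the hyperbolic sine. This gives
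$$
\cl_1q|_{z=0}=\sum_j\frac{\zeta^j}{(2j+1)!}\Big(\cl_1a_j-\int_0^\infty z^{2j+1}q(20,z)dz\Big).
$$
Integrating $\cl_1a_j^{(j)}$ by parts $j$ times, we find
$$
\cl_1\Delta=\sum_j\frac1{(2j+1)!}\Big(\sum_{i<j}\zeta^ia_j^{(j-1-i)}(20)-\zeta^j\int_0^\infty z^{2j+1}q(20,z)dz\Big).
$$
By \eqref{cauchy} and \eqref{split}, the right side is an entire function of $\zeta$, bounded by $C_ne^{80|\zeta|}$. The Paley-Wiener theorem, applied to $e^{-t}\Delta$, shows that $\Delta(t)=0$ for $t-20\ge80$.
\end{proof}

\begin{proposition}\label{wave}
For every $t>0$, $h(t)$ extends holomorphically to $c\in\cs$. The extension is $C^1$ in $t$ and satisfies $[h]\le1.47$ and
\begin{equation}\label{hest}
|h(t)|+|th'(t)|\le C\min\big(t^{-1}\Lambda(t),\ |c|(1+t)^{-1/2}\big).
\end{equation}
\end{proposition}
\begin{proof}
For $t\le200$ we use the power series. By Lemma \ref{picard} it gives $|h|+|th'|\le C|c|$. For $t\ge100$ we use $\ch[W](t-1)$. The two definitions agree on the overlap, by Lemma \ref{match}. By Lemma \ref{stab}(ii) and \eqref{lip}, the difference $e(t)=h(t)-h_c(t-1)$ satisfies
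$$
|e|+|te'|\le C|c|^{1/2}t^{-1}\Lambda(t)\le C|c|t^{-3/4},\qquad t\ge100.
$$
Together with \eqref{hc}, this proves \eqref{hest}. It also shows that
$$
|h(t)-h_c(t)|\le C|c|^{1/2}t^{-1}\Lambda(t)\quad\text{for all }t>0,
$$
where \eqref{hc} controls both the range $t\le100$ and the shift from $t-1$ to $t$. The norm $[t^{-1}\Lambda]$ is finite and independent of $c$. By Lemma \ref{size}, $[h]\le1.46+C|c|^{1/2}\le1.47$ for small $c_0$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}\label{concl}
After a translation we may assume $\operatorname{supp}\phi\subset[-R,0]$. By Proposition \ref{wave}, Proposition \ref{sideways} applies to $h$ with $T=|c|^{-2}$, uniformly in $c\in\cs$.

\subsubsection{Identification of $\cv[h]$}
Since $\cv[h](t)$ depends only on $h|_{(0,t)}$, we may compute it after cutting $h$ off smoothly on $[t,2t]$. If $|c|^2t$ is small, \eqref{split} shows that the truncated function satisfies the hypotheses of Proposition \ref{sideways} with $T=t$, for all phases of $c$. So $\cv[h](t,z)$ is holomorphic in a disc $|c|\le\ga t^{-1/2}$, with $\ga>0$ independent of $t$.

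Let $\tilde v^{(n)}$ be its Taylor coefficients. By \eqref{pest} and Cauchy's inequality, $\tilde v^{(n)}-\cp h^{(n)}$ is narrow. By \eqref{split}, so is $\tilde v^{(n)}-v^{(n)}$. If the coefficients agree below degree $n$, then $D(\tilde v^{(n)}-v^{(n)})=0$, and so $\tilde v^{(n)}=v^{(n)}$ for $z>0$. By analyticity and continuity in $z$, this holds on $\Sigma$. Consequently:
\begin{itemize}
\item for $x\ge0$, the function $-i\cv[h](t,\om x)$ is a holomorphic continuation of $\sum c^nu^{(n)}(t,x)$ to $c\in\cs$;
\item for $z\ge0$, $t\ge1$ and $c\in\cs$, we have $\cv[h](t,z)=W_1(t-1,z)$.
\end{itemize}

\subsubsection{Global existence and decay}
In \eqref{linear} take $B=\frac12t\jy^{-2}$. We have $|P_{t-b}|\le C|y||E|/t$ for $b\le t/2$, and $|h|+|bh'|\le C|c|b^{-1/2}$. Therefore
\begin{equation}\label{Ph}
|\cp h|\le C|c|t^{-1/2}|E|\quad\text{on }\Sigma.
\end{equation}
By \eqref{pest}, the other terms of $\cv[h]$ are $O(1/t)$. This is $O(|c|t^{-1/2})$ unless $|c|^2t$ is small, and in that case Lemma \ref{picard} gives the same bound. So the continuation is $O(|c|t^{-1/2})$ for $x\ge0$.

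The region $x\le-R$ is handled by the reflection $x\to-R-x$. For $-R\le x\le0$ and $t\ge37$, we apply Lemma \ref{stab} to $\phi(\cdot+x)$. The continuation is then $-iW_1(t-1,0)$, which is $O(1/t)$. For $t\le37$ the power series itself converges. Thus, for every $(t,x)$, the Picard series continues to a holomorphic function $\tilde u(t,x;c)$ on $\cs$, and
$$
|\tilde u|\le C|c|t^{-1/2}.
$$

Fix $T_1>0$. The set of $c\in\cs$ for which the $H^1$ solution $u$ exists on $[0,T_1]$ is open, and $u$ is holomorphic there. Let $\Omega$ be its component containing the small elements of $\cs$. On $\Omega$ we have $u=\tilde u$. The inequality $\|u^2\|_{H^1}\le C\|u\|_{L^\infty}\|u\|_{H^1}$ and Gronwall's lemma then bound $\|u(t)\|_{H^1}$ uniformly for $t\le T_1$ and $c\in\Omega$. By continuous dependence and the blow-up criterion, $\Omega$ is closed in $\cs$. Hence $\Omega=\cs$.

Since $T_1$ is arbitrary, $u$ is global and equals $\tilde u$. The same inequality in $H^s$ propagates regularity. With the local theory for $t\le1$, we obtain \eqref{decay}.

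\subsubsection{The self-similar limit}
Fix $c\in\cs$. By \eqref{hest}, $h\in L^1$ and $|h|+|th'|=O(t^{-1-\kappa})$. So \eqref{linear} with $B=t/2$ gives, locally uniformly on $\Sigma$,
$$
t\,\cp h(t,\sqrt t\,y)\to A'ye^{-y^2/4},\qquad A'=\frac1{2\sqrt\pi}\int_0^\infty h .
$$
Let $Q_t(y)=t(\cv[h]-\cp h)(t,\sqrt t\,y)$. By \eqref{pest} and the identity $p_z=\tilde p_z-\cp h$, these functions are $O(|E|^2)$ and locally Lipschitz on $\Sigma$, uniformly in large $t$. For real $y\ge0$, Lemma \ref{stab}(ii) and \eqref{rate} give
$$
t\,\cv[h](t,\sqrt t\,y)=t\,W_1(t-1,\sqrt t\,y)\to f(y).
$$
By the Arzel\`a-Ascoli theorem and the identity theorem, $Q_t$ converges locally uniformly on $\Sigma$ to an extension of $f-A'ye^{-y^2/4}$. This proves the extension of $f$, and \eqref{core} for $y\ge0$. Since the limit is $O(e^{-y^2/2})$ on the real axis, we also get $A'=A$.

The reflection gives the same limit for $x\le-R$. For $-R\le x\le0$, Lemma \ref{stab}(ii) and \eqref{rate} give $tu(t,x)\to-if(0)$ uniformly. This proves \eqref{core}.

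\subsubsection{Scattering}
By \eqref{Ph} and \eqref{horiz}, $|p_1|\le C/\jy$. So $|p|\le C\min(t^{-1/2},\jy^{-1})$ for $t\ge1$. With \eqref{pest}, this gives
$$
\|iu(t,x)-\cp h(t,\om x)\|_{L^2(x>0)}\le Ct^{-1/2}.
$$
Put $x=2t\xi$ and $J_t(\xi)=\cp h(t,\om x)/K_t(x)$. For $B\le t/2$, estimate \eqref{linear} reads
$$
J_t(\xi)=2\xi\int_0^B\frac{h(b)\,e^{i\xi^2b/(1-b/t)}}{(1-b/t)^{3/2}}\,db
+O\Big(\frac1\xi\Big(|h(B)|+\int_B^\infty|h'|\Big)\Big).
$$
Letting $t\to\infty$ and then $B\to\infty$, we see that for each $\xi>0$
$$
J_t(\xi)\to J(\xi)=2\xi\int_0^\infty h(b)e^{i\xi^2b}db .
$$
By \eqref{Ph}, $J_t$ is uniformly bounded. For $\xi\ge1$ and $t\ge2$, the choice $B=\xi^{-2}$ and \eqref{hest} give $|J_t(\xi)|\le C\xi^{-1}\log(2+\xi)$. Hence $J_t\to J$ in $L^2(0,\infty)$.

Define $\widehat{u_+}=-iJ$ for $\xi>0$. For $\xi<0$, define $\widehat{u_+}(\xi)=-ie^{iR\xi}\check J(-\xi)$, where $\check J$ comes from the reflected data. The interval $[-R,0]$ contributes $O(1/t)$ to the $L^2$ norm of $u(t)$. For any $u_+\in L^2$, the difference $e^{it\p_x^2}u_+-K_t(x)\widehat{u_+}(x/2t)$ tends to zero in $L^2$. This gives the first limit in \eqref{scat}. The second follows from $\int h=2\sqrt\pi A'=2\sqrt\pi A$, which holds for the reflected data as well. \qed

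\section{Regarding other phases and other data}\label{last}
The size of the sector of phases comes from the inequality
$$
\frac{2A}{\cos(\arg c)}<M_*,
$$
which links Lemma \ref{size} to Lemma \ref{super}. Neither side is optimal. Lemma \ref{super} discards the signs in \eqref{integral}, and Lemma \ref{size} discards the oscillation of $h_c$. We do not know the largest sector in which Theorem \ref{main} holds.

Compact support is used mainly in \eqref{split}, which says that outside the support of the data the solution consists of outgoing waves only. Data in weighted Sobolev spaces would also produce small incoming waves, which the sideways construction does not describe. We leave that case open, as well as the nonlinearities $\langle\nabla\rangle^\beta[u^2]$, $\beta>0$, of \cite{OS}, for which we have no analogue of \eqref{miura}.

\end{document}
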